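# Simplicial volume is monotone under ribbon concordance and ribbon homology cobordism

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if a knot $J$ is ribbon concordant to a knot $K$, then $\|S^3\setminus J\|\le\|S^3\setminus K\|$. This answers a question of Gordon from 1981. More generally, simplicial volume is monotone under every ribbon rational homology cobordism between compact 3‑manifolds with empty or toroidal boundary. If the upper end is hyperbolic, equality forces the two ends to be homeomorphic.

## 1. Introduction

All 3‑manifolds are compact, connected and oriented, with boundary a possibly empty union of tori. We write $\|Y\|$ for simplicial volume and $v_3$ for the volume of the regular ideal tetrahedron.

A *ribbon rational homology cobordism* from $Y_-$ to $Y_+$ is a 4‑manifold $W$ built from $Y_-\times[0,1]$ by attaching 1‑ and 2‑handles to the interior of $Y_-\times\{1\}$, with upper end $Y_+$ and with $H_*(W,Y_-;\mathbb Q)=0$; see [DLVW]. The exterior of a ribbon concordance from $J$ to $K$ is an example [Gor]. In that case we write $J\le K$.

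### Previous results

Perron–Shalen [PS] and Derbez [D, Proposition 1.2] studied integral homology cobordisms of this kind under the extra hypothesis that $\pi_1Y_-\to\pi_1W$ is onto. For Haken manifolds this hypothesis gives a degree-one map $Y_+\to Y_-$, so $\|Y_-\|\le\|Y_+\|$. Derbez proved that, for closed Haken manifolds, equality then implies $Y_-\cong Y_+$. Without the extra hypothesis, $W$ supplies no map between its ends.

Gordon asked whether $J\le K$ always implies $\|S^3\setminus J\|\le\|S^3\setminus K\|$ [Gor, Question 6.4]. He also asked whether every chain $K_1\ge K_2\ge\cdots$ stabilizes [Gor, Question 6.2]. Zemke [Z] proved that genus is monotone, and Agol [A] proved that $\le$ is a partial order. The best results on volume require a fibration:

- Agol and Ren [AR] proved Gordon's inequality when $K$ is fibered, in which case $J$ is fibered too.
- Baldwin, Hanselman and Sivek [BHS], extending [BS], proved $\|S^3\setminus J\|\le\frac{3\pi}{v_3}(2g-1)\log(\delta!)$ when $J$ is fibered. Here $g$ and $\delta$ are the genus and arc index of $K$.

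### New results

**Theorem A.** *If there is a ribbon rational homology cobordism from $Y_-$ to $Y_+$, then $\|Y_-\|\le\|Y_+\|$.*

**Theorem B.** *If moreover the interior of $Y_+$ is hyperbolic of finite volume and $\|Y_-\|=\|Y_+\|$, then there is an orientation-preserving homeomorphism $Y_-\to Y_+$ extending the given identification of the boundaries.*

**Corollary.** *For all knots $J\le K$ we have $\|S^3\setminus J\|\le\|S^3\setminus K\|$. The inequality is strict if $K$ is hyperbolic and $J\ne K$. Along any chain $K_1\ge K_2\ge\cdots$ the simplicial volume is eventually constant, and the chain stabilizes if infinitely many of its terms are hyperbolic.*

The last sentence follows because the set of simplicial volumes of 3‑manifolds is well ordered [Th]. The same statements hold for links and for closed 3‑manifolds. We do not settle Question 6.2 for chains of satellite knots. Theorem B needs some hypothesis on $Y_+$, since the unknot and the square knot both have volume zero.

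Theorem A follows from a statement about 2‑complexes.

**Theorem C.** *Let $Y$ be a closed 3‑manifold. Let $W$ be obtained from $Y$ by attaching finitely many 1‑cells and 2‑cells, with $H_2(W,Y;\mathbb Q)=0$. Then there is a real 3‑cocycle $c$ on $\pi_1W$ with $|c|\le v_3$ and $\langle c,[Y]\rangle=v_3\|Y\|$.*

### Outline

Unitary representations of $\pi_1Y$ extend over $W$, but they have no volume. The holonomy $\rho$ of a hyperbolic structure has the right volume, but there is no apparent reason for it to extend.

We connect the two through a congruence. Modulo $p$, the representation $1\oplus\mathrm{Sym}^{p-1}\rho$ is the permutation representation on $\mathbb P^1(\mathbb F_p)$. Allow the relators to fail by matrices of rank $o(p)$. We show that $1\oplus\mathrm{Sym}^{p-1}\rho$ then lies in an irreducible family whose generic point is unitary over a real closed field (§4). So arbitrarily small perturbations of it extend over $W$ (§5). Errors of rank $o(p)$ do not affect the normalized volume (§2).

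### Results used

**(GR)** [GR] Consider finitely many group equations $w_j(x_1,\dots,x_m)=1$ with coefficients in $U(n)$. If their exponent-sum vectors in $\mathbb Z^m$ are linearly independent, they have a solution in $U(n)$. The use of this theorem for ribbon concordance goes back to [Gor].

**(SV)** [Gr, So, Th] By geometrization, $v_3\|Y\|$ is the total volume of the hyperbolic JSJ pieces of the prime summands of $Y$. In particular the double of $Y$ has simplicial volume $2\|Y\|$. Also, 3‑manifold groups are residually finite [He].

**(L2)** Call actions of $\Lambda$ on finite sets $\Omega_i$ *asymptotically free* if each $\gamma\ne1$ has $o(|\Omega_i|)$ fixed points. For finitely presented $\Lambda$ one then has $\dim H^1(\Lambda;\mathbb Q[\Omega_i])/|\Omega_i|\to b_1^{(2)}(\Lambda)$ [ES1]. This limit is zero for the group of an aspherical Seifert or finite-volume hyperbolic 3‑manifold [LL].

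**(BC)** If $\mathcal T$ is a disjoint union of tori in $M$, then $H^3_b(M,\mathcal T)\to H^3_b(M)$ is an isometric isomorphism [BBFIPP]. So bounded classes can be evaluated on $[M,\partial M]$, and the evaluation is additive under cutting along tori. For hyperbolic $M$, the pullback of the bounded volume class of $PSL_2(\mathbb C)$ evaluates to $\operatorname{vol}M$ [BBI1].

Section 6 uses further standard facts about bounded cohomology, stated there.

## 2. A volume cocycle for the rank metric

For four pairwise independent vectors in a complex plane, let $\operatorname{vol}$ be the signed volume of the ideal tetrahedron they define. It is $GL_2(\mathbb C)$‑invariant, and $|\operatorname{vol}|\le v_3$. Five such vectors satisfy
$$\sum_i(-1)^i\operatorname{vol}(f_0,\dots,\widehat{f_i},\dots,f_4)=0.\tag{1}$$
Five vectors in $\mathbb C^3$, any three of them independent, satisfy
$$\sum_i(-1)^i\operatorname{vol}(f_0,\dots,\widehat{f_i},\dots,f_4 \bmod f_i)=0.\tag{2}$$
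Indeed, the five points of $\mathbb P^2$ lie on a smooth conic. Projection from any one of them identifies the conic with $\mathbb P^1$, so (2) follows from (1).

For a complete flag $F$ in $\mathbb C^n$, choose $f^j\in F^j\setminus F^{j-1}$. For flags $F_i$ and a multi-index $I=(j_i)$ with $j_i\ge0$, put $F^I=\sum_iF_i^{j_i}$. The flags are *generic* if $F^I=\mathbb C^n$ whenever $|I|=n$. For four generic flags define
$$B_n(F_0,\dots,F_3)=\sum_{|I|=n-2}\operatorname{vol}\big(f_0^{j_0+1},\dots,f_3^{j_3+1}\bmod F^I\big).$$
There are $\binom{n+1}3$ terms. This is the Borel cocycle of Goncharov [Gon] and Bucher–Burger–Iozzi [BBI2]. Parts (a) and (c) below are theirs. Part (b) is the additional estimate we need.

**Lemma 2.1.** *Let $F_0,\dots,F_4$ be generic.*

*(a) $\sum_i(-1)^iB_n(F_0,\dots,\widehat{F_i},\dots,F_4)=0$.*

*(b) Let $L=F_4^l$ with $l\le n-2$, and let $\bar F_i$ be the image of $F_i$ in $\mathbb C^n/L$. Then*
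$$|B_n(F_0,\dots,F_3)-B_{n-l}(\bar F_0,\dots,\bar F_3)|\le 2ln^2v_3.$$

*(c) Regard $\mathrm{Sym}^{n-1}\mathbb C^2$ as dual to the binary forms of degree $n-1$. For $z\in\mathbb P^1$, let $F(z)^j$ be the annihilator of the forms vanishing to order at least $j$ at $z$. These flags are generic at distinct points, and*
$$B_n(F(z_0),\dots,F(z_3))=\tbinom{n+1}3\operatorname{vol}(z_0,\dots,z_3).$$

*Proof.* For $I=(j_0,\dots,j_4)$ with $|I|=n-2$, let $v(I,i)$ be the volume of the four vectors $f_m^{j_m+1}$, $m\neq i$, modulo $F^I$. Relations (1) and (2) give
$$\sum_i(-1)^iv(I,i)=0\quad(|I|=n-2),\qquad \sum_i(-1)^iv(I+e_i,i)=0\quad(|I|=n-3).$$
Sum the first family of relations and subtract the second. Exactly the terms $v(I,i)$ with $j_i=0$ remain, which gives (a).

For (b), do the same using only the relations with $j_4<l$. The terms with $i=4$ telescope to the difference in (b). For each $i\ne4$, the remaining terms have $j_i=0$ and $j_4<l$, so there are at most $l\binom n2$ of them.

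In (c), genericity is Hermite interpolation. The quotient by $F^I$ is dual to the space of multiples of a fixed form of degree $n-2$, which we identify with the linear forms. The vector $f_i^{j_i+1}$ becomes a nonzero multiple of evaluation at $z_i$. So every term equals $\operatorname{vol}(z_0,\dots,z_3)$. ∎

Let $F_0,\dots,F_3$ be independent random flags with the $U(n)$‑invariant distribution. For $g_i\in GL_n(\mathbb C)$ put
$$\beta_n(g_0,\dots,g_3)=\tbinom{n+1}3^{-1}\,\mathbb E\,B_n(g_0F_0,\dots,g_3F_3).$$
This is a left-invariant cocycle bounded by $v_3$. It is continuous by dominated convergence.

If $L=\sum_i\operatorname{im}(g_i-g_i')$, then $g_iF_i$ and $g_i'F_i$ have the same image in $\mathbb C^n/L$. So Lemma 2.1(b) gives an absolute constant $C$ with
$$|\beta_n(g_0,\dots,g_3)-\beta_n(g'_0,\dots,g'_3)|\le \frac Cn\sum_i\operatorname{rank}(g_i-g_i').\tag{3}$$

Let $p$ range over an infinite set of primes, to be chosen in §3. From now on $n=p+1$, and $o(\cdot)$ refers to $p\to\infty$. Put
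$$\mathbb G=\prod_pGL_n(\mathbb C)\Big/\{(g_p):\operatorname{rank}(g_p-1)=o(n)\}.$$
Fix a nonprincipal ultrafilter on the set of primes. By (3), the ultralimit of the $\beta_n$ is a well-defined cocycle $\beta$ on $\mathbb G$, with $|\beta|\le v_3$.

**Lemma 2.2.** *The homomorphism $SL_2(\mathbb C)\to\mathbb G$ given by $g\mapsto(1\oplus\mathrm{Sym}^{p-1}g)_p$ pulls the bounded class of $\beta$ back to the bounded volume class.*

*Proof.* Apply Lemma 2.1(b) with $L$ the trivial summand. It shows that the pullback is the ultralimit of the cocycles $\beta_p\circ\mathrm{Sym}^{p-1}$.

Take independent uniform points $z_i\in\mathbb P^1$, and put $F_i'=F(z_i)$. By Lemma 2.1(c), using $F_i'$ instead of $F_i$ in the definition of $\beta_p$ gives $\mathbb E\operatorname{vol}(g_0z_0,\dots,g_3z_3)$. This cocycle represents the volume class.

Mixed tuples of the two kinds of flags are almost surely generic. So, by Lemma 2.1(a), the two cocycles differ up to sign by the coboundary of
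$$\tbinom{p+1}3^{-1}\sum_{i=0}^2(-1)^i\,\mathbb E\,B_p(g_0F_0,\dots,g_iF_i,g_iF'_i,\dots,g_2F'_2).$$
This cochain is bounded by $3v_3$. Now take ultralimits. ∎

## 3. A representation that detects the whole volume

In §§3–4, $Y$ is closed and irreducible with $\|Y\|>0$, and $\Gamma=\pi_1Y$. The JSJ decomposition makes $\Gamma$ the fundamental group of a graph of groups, with vertex groups $\Gamma_v$ and edge groups $\mathbb Z^2$. The graph may be a single vertex.

Lift the holonomy of each hyperbolic piece to $\rho_v:\Gamma_v\to SL_2(\mathbb K)$, where $\mathbb K\subset\mathbb C$ is a number field containing $i$. Let $p$ range over the sufficiently large primes that split completely in $\mathbb K$. For each one, choose field embeddings $\mathbb K\subset\mathbb Q_p\subset\mathbb C$ whose composite is the given inclusion. Then $i\in\mathbb Z_p$ and $\rho_v(\Gamma_v)\subset SL_2(\mathbb Z_p)$. The same choices can serve finitely many manifolds $Y$ at once.

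Let $H_p\subset GL_n(\mathbb Z_p)$ be the group of matrices congruent modulo $p$ to a permutation matrix. Let $\mathbb H\subset\mathbb G$ be the image of $\prod H_p$. Reduction modulo $p$ does not increase rank. So an element of $\mathbb H$ determines a sequence of permutations of $\Omega=\{1,\dots,n\}$, up to changes on $o(n)$ points.

Suppose we are given a homomorphism $\langle s_1,\dots,s_g\mid r_1,\dots,r_m\rangle\to\mathbb H$. Choose representatives $a_l\in H_p$ of the generators, and let $\sigma_l$ be the permutation matrix congruent to $a_l$. The free group acts on $M_n(\mathbb F_p)$ through conjugation by the $\sigma_l$. Fox derivatives then define
$$d:M_n(\mathbb F_p)^g\to M_n(\mathbb F_p)^m,\qquad (d\xi)_j=\sum_l\frac{\partial r_j}{\partial s_l}\cdot\xi_l .$$

**Proposition 3.1.** *There is a homomorphism $\alpha:\Gamma\to\mathbb H$ with the following properties.*

*(a) $\langle\alpha^*\beta,[Y]\rangle=v_3\|Y\|$.*

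*(b) The associated permutations are asymptotically free on some nonabelian free subgroup of $\Gamma$.*

*(c) For any finite presentation of $\Gamma$, $\dim\ker d\le n^2+o(n^2)$.*

*Proof.* **The pieces.** Forms of degree $p-1$ over $\mathbb F_p$ define functions on the $p+1$ points of $\mathbb P^1(\mathbb F_p)$. This assignment is injective, because a nonzero form has at most $p-1$ zeros. Each of these functions has sum zero, as one checks on monomials, while the constant function $1$ has sum $1$. We obtain the classical isomorphism
$$\mathbb F_p[\mathbb P^1(\mathbb F_p)]\cong1\oplus\mathrm{Sym}^{p-1}\mathbb F_p^2.$$
So, for a hyperbolic piece, a $GL_n(\mathbb Z_p)$‑conjugate $\lambda_v$ of $1\oplus\mathrm{Sym}^{p-1}\rho_v$ takes values in $H_p$. Its reductions are asymptotically free, because each $\gamma\ne1$ has at most two fixed points for large $p$.

For a Seifert piece, residual finiteness gives asymptotically free permutation representations $\lambda_v$ on $\Omega$. Take copies of the regular action of a slowly growing finite quotient, together with $o(n)$ fixed points.

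**Gluing.** We adapt the usual argument for amalgamating sofic groups over amenable subgroups; compare [ES2]. Let $\lambda,\lambda':\mathbb Z^2\to H_p$ have asymptotically free reductions. We claim that they are conjugate in $\mathbb H$.

Fix $m$. By the Rokhlin lemma, for each of the two actions, all but $o(n)$ points of $\Omega$ are covered by disjoint tiles $[0,m)^2\cdot\omega$ of size $m^2$. Use the same number of tiles for both actions.

Take the vectors $\lambda(\gamma)e_\omega$, where $\gamma\in[0,m)^2$ and $\omega$ is the base point of a tile, together with the standard basis vectors of the uncovered points. Modulo $p$ they are the standard basis in some order, so they form a basis of $\mathbb Z_p^n$. Do the same for $\lambda'$.

The matrix taking the first basis to the second lies in $H_p$. It intertwines each generator of $\mathbb Z^2$ on all but $n/m+o(n)$ basis vectors. Letting $m\to\infty$ slowly proves the claim.

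Assigning these conjugators to the edges of the graph of groups defines $\alpha$. Its restriction to each $\Gamma_v$ is conjugate in $\mathbb H$ to $\lambda_v$. A hyperbolic piece gives (b).

Conjugation does not change bounded classes. So, by Lemma 2.2 and (BC), each hyperbolic piece contributes its volume to $\langle\alpha^*\beta,[Y]\rangle$. Seifert pieces contribute zero, since their simplicial volume is zero. This proves (a).

**Cohomology.** Each $\Gamma_v$ acts asymptotically freely on $\Omega\times\Omega$, so $\dim H^1(\Gamma_v;\mathbb Q[\Omega^2])=o(n^2)$ by (L2). The integer matrices computing this group have $O(n^2)$ columns, each of bounded length. By Hadamard's inequality, a largest nonzero minor has absolute value at most $e^{O(n^2)}$. If the rank drops by $b$ modulo $p$, that minor is divisible by $p^b$. Hence $b=O(n^2/\log p)$, and
$$\dim H^1(\Gamma_v;M_n(\mathbb F_p))=o(n^2).\tag{4}$$

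Let $\mathcal R$ be the ring $\prod_p\operatorname{End}(M_n(\mathbb F_p))$ modulo sequences of rank $o(n^2)$. Conjugation defines a homomorphism $\mathbb H\to\mathcal R^\times$, which makes $\mathcal R$ a left $\mathbb H$‑module.

An element of $\mathcal R^g$ is a sequence of linear maps $M_n(\mathbb F_p)\to M_n(\mathbb F_p)^g$, up to rank $o(n^2)$. So for a finitely presented group $\Lambda\to\mathbb H$, the group $H^1(\Lambda;\mathcal R)$ vanishes exactly when $\ker d$ lies, up to $o(n^2)$ dimensions, in the image of $\xi\mapsto((1-s_l)\xi)_l$.

By (4), $H^1(\Gamma_v;\mathcal R)=0$. A nontrivial element $\gamma$ of an edge group has $o(n^2)$ cycles on $\Omega^2$, so $1-\gamma$ is invertible in $\mathcal R$. Thus $H^0$ of each edge group vanishes. Mayer–Vietoris gives $H^1(\Gamma;\mathcal R)=0$, which implies (c). ∎

## 4. Unitary interpolation

A Heegaard splitting gives a presentation $\Gamma=\langle s_1,\dots,s_g\mid r_1,\dots,r_g\rangle$ and words $u_1,\dots,u_g$ that generate $\Gamma$ and satisfy
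$$\prod_{j=1}^g[r_j,u_j]=1\quad\text{in the free group.}\tag{5}$$
To obtain them, take standard generators $r_j,u_j$ of the surface group, with the $r_j$ meridians of one handlebody. Then map them to the group of the other handlebody. Let $a=(a_l)$ and $\sigma=(\sigma_l)$ represent $\alpha$ as in §3.

Put $A=\mathbb Z_{(p)}$. For matrices over a power series ring $A[i][[t]]$, let $*$ denote conjugate transpose, with the variables $t$ treated as real. Ranks are taken over the fraction field. Since $i\in\mathbb Z_p$, these series can be evaluated at any point with coordinates in $p\mathbb Z_p$.

**Proposition 4.1.** *For every large $p$ there are finitely many variables $t$ and a tuple $s(t)\in GL_n(A[i][[t]])^g$ such that:*

*(a) $s_l(t)^*s_l(t)=1$ for all $l$;*

*(b) $s(t^0)=a$ for some $t^0$ with coordinates in $p\mathbb Z_p$;*

*(c) $\operatorname{rank}(r_j(s(t))-1)=o(n)$ for all $j$.*

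We need two lemmas. Write $\operatorname{Cay}(z)=(1+z)(1-z)^{-1}$. This map is a bijection from skew-Hermitian series with constant term $0$ to unitary series with constant term $1$. It satisfies $\operatorname{rank}(\operatorname{Cay}(z)-1)=\operatorname{rank}z$.

**Lemma 4.2.** *Let $z_1,\dots,z_m$ be skew-Hermitian matrices over $A[i][[t]]$ with constant term $0$. There are matrices $C_j$ with constant term $1$ such that*
$$\operatorname{Cay}(z_1)\cdots\operatorname{Cay}(z_m)=\operatorname{Cay}\Big(\sum_jC_jz_jC_j^*\Big).$$

*Proof.* By induction it suffices to treat $m=2$. Use the block matrices
$$z=\begin{pmatrix}z_1&0\\0&z_2\end{pmatrix},\qquad\Theta=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad\Psi=(1\ \ 1).$$
For a vector $v$, let $(y_1,y_2)^{\mathsf T}=(1-z\Theta)^{-1}z\Psi^*v$. This means that $y_1=z_1(v+y_2)$ and $y_2=z_2(v-y_1)$.

Then $\operatorname{Cay}(z_2)$ sends $v-y_1-y_2$ to $v-y_1+y_2$, and $\operatorname{Cay}(z_1)$ sends this to $v+y_1+y_2$. So the product is $\operatorname{Cay}(\Psi(1-z\Theta)^{-1}z\Psi^*)$.

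Let $f(x)=(1-x)^{-1/2}\in\mathbb Z[\frac12][[x]]$. Since $(z\Theta)^*=\Theta z$, we have $(1-z\Theta)^{-1}z=f(z\Theta)\,z\,f(z\Theta)^*$. Take $(C_1\ C_2)=\Psi f(z\Theta)$. ∎

**Lemma 4.3.** *Let $1\le k<p-1$, and let $\mathcal I\subset M_n(\mathbb F_p)^g$ be a subspace of codimension at most $k^2$. There are $U\in M_{n\times k}(\mathbb F_p)$ and $U'\in M_{k\times n}(\mathbb F_p)$ with*
$$\mathcal I+\big(U\,M_{k\times n}+M_{n\times k}\,U'\big)^g=M_n(\mathbb F_p)^g.$$

*Proof.* Regard the annihilator $\mathcal C$ of $\mathcal I$ under the trace pairing as a space of maps $\mathbb F_p^n\to\mathbb F_p^{gn}$. It suffices to find at most $k$ vectors $v$ and at most $k$ coordinate functionals $\psi$ such that no nonzero $c\in\mathcal C$ satisfies all the conditions $cv=0$ and $\psi c=0$.

As long as some $v$ has $\dim\mathcal Cv>k$, record $v$ and replace $\mathcal C$ by $\{c:cv=0\}$. This happens at most $k-1$ times. Then record a $v$ maximizing $m=\dim\mathcal Cv\le k$, and let $c_1v,\dots,c_mv$ be a basis of $\mathcal Cv$.

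Suppose that $cv=0$ and $cw\notin\mathcal Cv$. The vectors
$$c_1(v+xw),\ \dots,\ c_m(v+xw),\ cw$$
are independent at $x=0$. Hence they are independent for all but at most $m$ values of $x$, and so for some $x\ne0$. As $c(v+xw)=x\,cw$, this contradicts maximality.

So every $c$ with $cv=0$ has image in $\mathcal Cv$. Choose $m$ coordinate functionals that are jointly injective on $\mathcal Cv$. ∎

### Proof of Proposition 4.1

Fix $\varepsilon>0$. We construct $s(t)$ with the ranks in (c) at most $2\varepsilon n+o(n)$. Letting $\varepsilon\to0$ slowly then proves the proposition.

Let $\mathfrak u$ be the free $A$‑module of skew-Hermitian $n\times n$ matrices over $A[i]$. Since $p$ splits, $A[i]\otimes_A\mathbb Z_p\cong\mathbb Z_p\times\mathbb Z_p$, with conjugation exchanging the factors. We use two consequences, over both $\mathbb Z_p$ and $\mathbb F_p$:

- Evaluation identifies $\mathfrak u\otimes\mathbb Z_p$ with $M_n(\mathbb Z_p)$.
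- For an unconstrained rectangular matrix variable $Q$, the values of $Q$ and $Q^*$ can be prescribed independently.

Choose $k=o(n)$ with $\operatorname{rank}(r_j(a)-1)\le k$. Put $E_j=r_j(\sigma)$. For a permutation matrix $E$, the rank of $E-1$ does not depend on the field. So $\operatorname{rank}(E_j-1)\le k$ too.

**Step 1: the errors satisfy a linear identity.** Take variables $\xi\in\mathfrak u^g$, and put $s_l=\operatorname{Cay}(\xi_l)\sigma_l$. Define skew-Hermitian series $x_j(\xi)$ by
$$r_j(s)=\operatorname{Cay}(x_j)E_j.$$
The linear part of $x$, modulo $p$, is $d$.

Put $c_j=[E_j,u_j(s)]$, $w_j=c_1\cdots c_{j-1}$ and $w_j'=w_jE_ju_j(s)E_j^{-1}$. These matrices are unitary, and $\operatorname{rank}(c_j-1)\le2k$. Identity (5) becomes
$$\prod_j\operatorname{Cay}(w_jx_jw_j^*)\operatorname{Cay}(-w'_jx_jw_j'^*)=(c_1\cdots c_g)^{-1}.$$
By Lemma 4.2, the matrix $\sum_j(G_jx_jG_j^*-G_j'x_jG_j'^*)$ has rank at most $2gk$, for some $G_j,G_j'$ with the same constant terms as $w_j,w_j'$.

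Put $y_j=G_jx_jG_j^*$ and $S_j=G_j'G_j^{-1}$. On $g$‑tuples of matrices define
$$\partial z=\sum_j(z_j-S_jz_jS_j^*).$$
Then
$$\operatorname{rank}\partial y\le2gk.\tag{6}$$
The constant term of $S_j$ is a permutation $\tau_j$, which agrees with $u_j(\sigma)$ outside $o(n)$ points. The linear part $d'$ of $y$ modulo $p$ differs from $d$ by an operator of rank $o(n^2)$.

**Step 2: a forest with a small trunk.** Consider the graph on $\Omega$ with edges from $\omega$ to $\tau_j\omega$. By Proposition 3.1(b), there is $\ell$ such that, for each fixed $R$, all but $o(n)$ vertices have an $R$‑ball of size at least $3^{\lfloor R/\ell\rfloor}$. In particular the graph has $o(n)$ components.

Among the vertices with such large balls, choose a maximal set with mutual distances greater than $2R$. Add the $o(n)$ exceptional vertices. The resulting set $D$ satisfies $|D|\le 3^{-\lfloor R/\ell\rfloor}n+o(n)$, and every vertex is within distance $2R$ of $D$.

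Within each component, connect the points of $D$ by paths of length at most $4R+1$. At most $|D|$ paths are needed in total. This gives a set $T$ that is connected in each component and has $|T|\le(4R+1)|D|$. Fix $R$ so that $|T|\le\varepsilon n$ for large $p$.

In each component choose a rooted spanning tree of $T$, and extend it using shortest paths to $T$. We obtain a spanning forest with $o(n)$ roots. The set $T$ is closed under passing to parents, and every vertex reaches $T$ after at most $2R$ such steps.

**Step 3: inverting $\partial$ with control on rank.** For a root $\omega$, put $f_\omega=e_\omega$. Every other vertex can be written $\omega=\tau_j^{\pm1}\omega'$, where $\omega'$ is its parent. Fix one such label $(j,\pm)$ for $\omega$, and put $f_\omega=S_j^{\pm1}f_{\omega'}$.

The vector $f_\omega$ has constant term $e_\omega$, so the $f_\omega$ form a basis. In this basis, let $P_0$ be the coordinate projection onto the roots, and $P_j^\pm$ the projection onto the vertices labelled $(j,\pm)$. For a matrix $Z$ define
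$$\Phi Z=\sum_j\Big(S_j^{-1}P_j^+Z(S_j^{-1})^*+S_jP_j^-ZS_j^*\Big),\qquad (bZ)_j=P_j^-Z-S_j^{-1}P_j^+Z(S_j^{-1})^*.$$
Direct substitution gives $\partial bZ=(1-P_0)Z-\Phi Z$.

If the image of $Z$ lies in the span of certain $f_\omega$, then the image of $\Phi Z$ lies in the span of their parents. So $\Phi$ is nilpotent. The operator $h_0=\sum_{m\ge0}b\,\Phi^m$ therefore satisfies
$$\partial h_0Z=Z-P_0\sum_m\Phi^mZ.$$
In $h_0Z$, the terms with $m\ge2R$ have image in the span of $\{f_\omega:\omega\in T\}$. The remaining terms have total rank at most a constant $C_R$ times $\operatorname{rank}Z$.

Let $q$ be the operation that sets the root rows and root columns of a matrix to zero. For skew-Hermitian $Z$ with $qZ=Z$, define $hZ=\frac12(h_0Z-(h_0Z)^*)$, componentwise. Both $q$ and $\partial$ commute with $*$, so
$$q\,\partial hZ=Z,\qquad\operatorname{rank}(hZ)_j\le2C_R\operatorname{rank}Z+2\varepsilon n.\tag{7}$$
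Statements (6) and (7) remain true after substituting power series without constant term for the variables.

**Step 4: a smooth system of equations.** Let bars denote constant terms modulo $p$. Differentiating (5) gives $\sum_j(1-u_j)\,\partial r_j/\partial s_l=0$ in $\mathbb Z\Gamma$. Hence $\bar\partial d'$ has rank $o(n^2)$.

By (7), $\bar\partial$ is injective on $\operatorname{im}\bar h$, a space of dimension $n^2-o(n^2)$. So $\operatorname{im}\bar h\cap\operatorname{im}d'$ has dimension $o(n^2)$. By Proposition 3.1(c), $\operatorname{rank}d'\ge(g-1)n^2-o(n^2)$. Thus
$$\mathcal I=\operatorname{im}d'+\operatorname{im}\bar h$$
has codimension $o(n^2)$. Enlarge $k=o(n)$ so that this codimension is at most $k^2$, and take $U,U'$ from Lemma 4.3.

Since $a\equiv\sigma \pmod p$, there is $\xi^0\in pM_n(\mathbb Z_p)^g$ with $s(\xi^0)=a$. The matrix $y_j(\xi^0)$ is divisible by $p$. Its rank is that of $r_j(a)E_j^{-1}-1$, which is at most $2k$. So we can write $y_j(\xi^0)=pU_jL_j$ over $\mathbb Z_p$, with $U_j$ of size $n\times2k$.

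Put $\kappa=(2g+1)k$. Choose $V_0\in M_{n\times\kappa}(A[i])$ with two properties. Its value modulo $p$ is $(U_1\cdots U_g\ U)$, and the value of $V_0^*$ modulo $p$ includes the rows of $U'$.

Introduce further variables $Z\in q\mathfrak u$, $V_1\in M_{n\times\kappa}(A[i])$ and $Q_j\in M_{\kappa\times n}(A[i])$. Put $V=V_0+V_1$, and consider the system
$$y_j(\xi)=(hZ)_j+VQ_j-Q_j^*V^*\qquad(1\le j\le g).\tag{8}$$
Both sides are skew-Hermitian. So (8) consists of $gn^2$ power series equations over $A$, without constant terms. Its linear part is surjective modulo $p$, by the choice of $U$ and $U'$.

Complete these series to a formal coordinate system over $A$ by adding linear coordinates $t$. The formal inverse function theorem gives a solution of (8) over $A[[t]]$. Moreover, every solution of (8) with coordinates in $p\mathbb Z_p$ is a value of this formal solution. The formal solution defines $s(t)$, and (a) holds by construction.

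For (b), we exhibit a solution with coordinates in $p\mathbb Z_p$. Take $\xi=\xi^0$ and $Z=0$. Choose $V_1\equiv0$ so that the first $g$ blocks of $V$ are exactly the $U_j$. Let $Q_j$ have $pL_j$ in block $j$ and zero elsewhere. Give $V_1^*$ and every $Q_j^*$ the value $0$.

**Step 5: the rank bound.** Apply $q\partial$ to (8) along the formal solution. By (6) and the first part of (7),
$$\operatorname{rank}Z\le2gk+4g\kappa=o(n).$$
Then (8) and the second part of (7) give $\operatorname{rank}y_j\le2\varepsilon n+o(n)$. Finally, $\operatorname{rank}(r_j(s(t))-1)\le\operatorname{rank}y_j+k$. ∎

## 5. Proofs of Theorems C and A

*Proof of Theorem C.* We may assume $\|Y\|>0$. Let $Y_1,\dots,Y_m$ be the prime summands of positive simplicial volume, and put $\Lambda=\pi_1Y_1*\cdots*\pi_1Y_m$. The projection $\pi_1Y\to\Lambda$ sends $[Y]$ to $\sum[Y_j]$.

Apply Proposition 3.1 to each factor, using one set of primes. By (SV) we obtain $\alpha:\Lambda\to\mathbb G$ with $\langle\alpha^*\beta,[Y]\rangle=v_3\|Y\|$.

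Apply Proposition 4.1 to each factor, with disjoint sets of variables. Collect the results into one unitary tuple $s(t)$, indexed by all the generators of $\Lambda$. It specializes to the tuple $a$ representing $\alpha$. Every defining relator $r$ satisfies $\operatorname{rank}(r(s(t))-1)\le k_p$, for some $k_p=o(n)$.

The group $\pi_1W$ is obtained from $\pi_1Y$ by adding generators $x$ and relators $w_j$. The exponent sums of the $w_j$ in $x$ form the cellular boundary map of $(W,Y)$. They are linearly independent because $H_2(W,Y;\mathbb Q)=0$. Project the coefficients to $\Lambda$, and regard the relators as words $w_j(s,x)$.

Fix $p$. Let $\mathcal S$ be the set of tuples $s$ of invertible $n\times n$ matrices for which the system $w_j(s,x)=1$ is solvable in $GL_n$. By Chevalley's theorem, $\mathcal S$ is constructible and defined over $\mathbb Q$.

The fraction field of $A[[t]]$ can be ordered; let $\mathbb L$ be a real closure. For fixed $n$ and fixed words, (GR) is a first-order statement about $\mathbb R$. By Tarski's theorem it also holds over $\mathbb L$. Since $s(t)$ is unitary, the system $w_j(s(t),x)=1$ has a solution over $\mathbb L(i)$.

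Let $\mathcal Z$ be the irreducible $\mathbb Q(i)$‑variety of tuples whose generic point is $s(t)$. It has three properties:

- The bounds $\operatorname{rank}(r(s)-1)\le k_p$ hold throughout $\mathcal Z$.
- The tuple $a$ lies in $\mathcal Z(\mathbb Q_p)\subset\mathcal Z(\mathbb C)$, because evaluation at $t^0$ preserves polynomial relations over $\mathbb Q(i)$.
- The set $\mathcal S$ contains the generic point of $\mathcal Z$, and hence a nonempty Zariski open subset. So $\mathcal S\cap\mathcal Z(\mathbb C)$ is dense in $\mathcal Z(\mathbb C)$ in the Euclidean topology.

Since $\beta_n$ is continuous, we can choose $a'\in\mathcal S\cap\mathcal Z(\mathbb C)$ so close to $a$ that
$$\big|\beta_n(\gamma_0(a'),\dots,\gamma_3(a'))-\beta_n(\gamma_0(a),\dots,\gamma_3(a))\big|<1/p$$
for all words $\gamma_i$ of length at most $p$. Choose $x'$ with $w_j(a',x')=1$ for all $j$.

As $p$ varies, the pairs $(a',x')$ define a homomorphism $\alpha':\pi_1W\to\mathbb G$. On $\pi_1Y$, the cocycles $\alpha'^*\beta$ and $\alpha^*\beta$ are equal. Take $c=\alpha'^*\beta$. ∎

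*Proof of Theorem A.* Suppose first that the ends are closed. They are homologous in $W$, so the cocycle $c$ of Theorem C gives
$$v_3\|Y_-\|=\langle c,[Y_-]\rangle=\langle c,[Y_+]\rangle\le v_3\|Y_+\|.\tag{9}$$
In general, double $W$ along $\partial Y_-\times[0,1]$. The result is a ribbon rational homology cobordism between the doubles of $Y_-$ and $Y_+$. Now apply (SV). ∎

## 6. The case of equality

**Proposition 6.1.** *Let $M$ be hyperbolic of finite volume, with group $\Gamma\subset G=PSL_2(\mathbb C)$. Let $\varphi:\Gamma\to\Lambda$ be a homomorphism, and let $c$ be a 3‑cocycle on $\Lambda$ with $|c|\le v_3$. If $\langle\varphi^*c,[M,\partial M]\rangle=\operatorname{vol}M$, then $\varphi$ is injective.*

*Proof.* We use the following facts [Mo, BM, BBI1].

- The action of $\Gamma$ on $S^2$ is amenable, and the $\Gamma$‑invariant $L^\infty$ cochains on $S^2$ compute $H_b^*(\Gamma)$.
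- Every $G$‑invariant $L^\infty$ 3‑cocycle on $S^2$ is a multiple of $\operatorname{vol}$.
- Averaging a $\Gamma$‑invariant cocycle $F$ over $\Gamma\backslash G$ gives the multiple with coefficient $\langle F,[M,\partial M]\rangle/\operatorname{vol}M$.

Suppose that $N=\ker\varphi$ contains an element $\gamma\ne1$.

**A boundary cocycle.** By amenability there are measurable maps $\mu_j:S^2\to\operatorname{Prob}(\Gamma)$ with $\|\delta\mu_j(z)-\mu_j(\delta z)\|_1\to0$ for every $\delta\in\Gamma$. Integrate a bounded group cochain against $\mu_j(z_0)\otimes\mu_j(z_1)\otimes\cdots$, and take a weak‑$*$ ultralimit. This defines a chain map that extends the identity on constants and is equivariant in each variable separately.

So $\varphi^*c$ is represented by a $\Gamma$‑invariant cocycle $F$ on $(S^2)^4$, with $|F|\le v_3$, that is $N$‑invariant in its first variable.

Let $\zeta$ be a primitive cube root of unity, and put $F_g(z)=F(gz,g1,g\zeta,g\zeta^2)$. For almost every $g$, this function is invariant under $g^{-1}Ng$. Its average over $g\in\Gamma\backslash G$ is $\operatorname{vol}(z,1,\zeta,\zeta^2)$. For the appropriate choice of $\zeta$, this average has its maximum $v_3$ at $0$ and its minimum $-v_3$ at $\infty$. It is smooth near both points.

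For a constant $C_1$ to be chosen, define
$$\Delta_\eta(g)=\operatorname*{avg}_{|z|<\eta}\,(v_3-F_g)+\operatorname*{avg}_{|1/z|<C_1\eta}(v_3+F_g)\ \ge0,$$
using spherical area. Then for every compact $\mathcal K\subset G$,
$$\int_{\mathcal K}\Delta_\eta\,dg=O(\eta^2).\tag{10}$$

**Many elements of $N$ with bounded derivative.** Choose a $G$‑conjugate $h$ of $\gamma$ with $h(0)$ and $h(\infty)$ finite. Let $a_t(z)=e^{-t}z$. By ergodicity of the frame flow, the forward orbit $\Gamma ga_t$ is dense for almost every $g$. So there are $t_j\to\infty$ and $\Gamma$‑conjugates $\nu_j$ of $\gamma$ with
$$g^{-1}\nu_jg=a_{t_j}h_ja_{-t_j},\qquad h_j\to h.$$
These maps send both $0$ and $\infty$ to points tending to $0$, so infinitely many of them are distinct. Their derivatives at $0$ tend to $h'(0)$. Thus, for almost every $z\in S^2$, there are distinct $\nu_j\in N$ with $\nu_jz\to z$ and $|\nu_j'(z)|\to|h'(0)|$, where the derivative on the left is spherical.

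Choose disjoint closed discs $O,O'\subset S^2$ with $\gamma O\subset\operatorname{int}O'$. For $\nu\in N$ put
$$O_\nu=\{z\in O:\ \nu z\in\operatorname{int}O',\ \ C_0^{-1}\le|\nu'(z)|\le C_0\}.$$
If $C_0$ is large, the elements $\gamma\nu_j$ show that almost every $z\in O$ lies in infinitely many $O_\nu$. Hence
$$\sum_{\nu\in N}\operatorname{area}(O_\nu)=\infty.\tag{11}$$

**The contradiction.** Trivialize the $\mathbb C^*$‑bundle $g\mapsto(g0,g\infty)$ over $O\times O'$. Let $\mathcal K$ be the product of $O\times O'$ with a closed disc in $\mathbb C^*$. On $\mathcal K$, Haar measure is comparable to product measure.

Fix a finite set $N_0\subset N$. Suppose that $g\in\mathcal K$ satisfies $g0\in O_\nu$ and $\operatorname{dist}(g\infty,\nu g0)<\eta$ for some $\nu\in N_0$. For small $\eta$, the map $g^{-1}\nu g$ sends $\{|z|<\eta\}$ into $\{|1/z|<C_1\eta\}$, with Jacobian bounded above and below. Both $C_1$ and these bounds depend only on $\mathcal K$ and $C_0$. Since
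$$\big(v_3-F_g(z)\big)+\big(v_3+F_g(g^{-1}\nu gz)\big)=2v_3,$$
we get $\Delta_\eta(g)\ge c_0$ for almost every such $g$, with $c_0>0$ independent of $N_0$.

For all but finitely many $z$, the points $\nu z$ with $\nu\in N_0$ are distinct. Fatou's lemma therefore gives
$$\liminf_{\eta\to0}\ \eta^{-2}\int_{\mathcal K}\Delta_\eta\,dg\ \ge\ c_1\sum_{\nu\in N_0}\operatorname{area}(O_\nu),$$
with $c_1>0$ independent of $N_0$. This contradicts (10) and (11). ∎

*Proof of Theorem B.* In the closed case, (9) gives $\langle c,[Y_+]\rangle=\operatorname{vol}Y_+$. If there is boundary, apply (9) to the double. By (BC), each half contributes at most $\operatorname{vol}Y_+$, so each contributes exactly that amount. In both cases, Proposition 6.1 shows that $\pi_1Y_+\to\pi_1W$ is injective.

This map is also surjective, since $W$ is built from $Y_+$ using 2‑ and 3‑handles. As $Y_+$ is aspherical, there is a retraction $W\to Y_+$ extending the projection of $\partial Y_-\times[0,1]$. Its restriction $f:Y_-\to Y_+$ has degree one, so it is onto on $\pi_1$.

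The map $\pi_1Y_-\to\pi_1W$ is injective, as observed in [Gor]. Indeed, finite unitary representations separate the elements of $\pi_1Y_-$, and they extend over $W$ by (GR). Thus $f$ induces an isomorphism on $\pi_1$, and $Y_-$ is irreducible by the Poincaré conjecture.

It follows that $f$ is homotopic, relative to the boundary, to a homeomorphism. This is Waldhausen's theorem [W] if the boundary is nonempty, and geometrization with Mostow rigidity otherwise. For knot or link exteriors the homeomorphism preserves meridians, so it extends over $S^3$. ∎
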